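\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{clm}[thm]{Claim}
\newtheorem{qns}[thm]{Question}
\newtheorem*{alg}{Algorithm for finding squared Hamilton cycles}
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\newcommand{\nN}{\overline{N}}

\title{The exact codegree threshold for the square of a Hamilton cycle in 3-graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A squared Hamilton cycle in a $3$-graph is a cyclic ordering of its vertices in which any four consecutive vertices span a $K_4^3$.
Let $h(n)$ be the least minimum codegree that forces such a cycle in a $3$-graph of order~$n$.
Bandyopadhyay, Lo and Mycroft~\cite{BLM} proved that $\lfloor 3n/4\rfloor-1\le h(n)\le(7/9+o(1))n$.

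In this paper, we determine the threshold exactly: $h(n)=\lfloor 3n/4\rfloor$ for all large~$n$.
It follows that the threshold for a spanning squared path is $\lceil 3n/4\rceil-1$.
The proof rests on a classification of the $3$-graphs of minimum codegree $(3/4-o(1))n$ whose copies of $K_4^3$ are not robustly connected.
There are exactly three families.
\end{abstract}

\section{Introduction}\label{sec:intro}

Corr\'adi and Hajnal~\cite{CH} proved that a graph of order $n\in3\mathbb Z$ with minimum degree at least $2n/3$ has a $K_3$-factor.
P\'osa conjectured that the same degree forces the square of a Hamilton cycle, that is, a cyclic ordering in which any three consecutive vertices form a triangle.
Koml\'os, S\'ark\"ozy and Szemer\'edi~\cite{KSS} proved this for large~$n$.
Our subject is the corresponding exact problem for $3$-graphs.

A \emph{$3$-graph} $H$ consists of a vertex set $V$ and a set of triples from~$V$, called edges.
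Its \emph{minimum codegree} $\delta_2(H)$ is the largest $d$ such that every pair of vertices lies in at least $d$ edges.
A \emph{tetrahedron} is a copy of $K_4^3$, the complete $3$-graph on four vertices.
A \emph{squared path} is a sequence of at least three distinct vertices in which any three vertices lying within four consecutive positions form an edge.
\emph{Squared cycles} are defined in the same way from cyclic sequences.
Let $h(n)$ be the smallest $d$ such that every $3$-graph of order $n$ with $\delta_2(H)\ge d$ has a \emph{squared Hamilton cycle}, that is, a spanning squared cycle.

For tight Hamilton cycles, where only consecutive triples have to be edges, R\"odl, Ruci\'nski and Szemer\'edi found the threshold first asymptotically~\cite{RRS1} and then exactly~\cite{RRS2}. It is $\lfloor n/2\rfloor$ for large~$n$.
For $K_4^3$-factors, Lo and Markstr\"om~\cite{LM} showed that the threshold is $(3/4+o(1))n$, matching a construction of Pikhurko~\cite{Pik}.
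Keevash and Mycroft~\cite{KM} showed that for large $n\in4\mathbb Z$ it is $3n/4-2$ if $8\mid n$, and $3n/4-1$ otherwise.
When $4\mid n$, a squared Hamilton cycle contains a $K_4^3$-factor.
Bedenknecht and Reiher~\cite{BR} proved that $h(n)\le(4/5+o(1))n$; see~\cite{LS,PSS} for extensions to other powers and uniformities.
Recently, Bandyopadhyay, Lo and Mycroft~\cite{BLM} proved that
\[
\lfloor 3n/4\rfloor-1\le h(n)\le(7/9+o(1))n,
\]
and conjectured that $h(n)=(3/4+o(1))n$.
We determine the exact value.

\begin{thm}\label{thm:main}
There exists an integer $n_0$ such that $h(n)=\lfloor 3n/4\rfloor$ for all $n\ge n_0$.
\end{thm}

\begin{cor}\label{cor:path}
For large $n$, every $3$-graph $H$ of order $n$ with $\delta_2(H)\ge\lceil 3n/4\rceil-1$ has a spanning squared path. This bound is best possible for every large~$n$.
\end{cor}

At the exact threshold, almost all tetrahedra may fall into two families with very few connections between them, and a squared Hamilton cycle may have to use both families.
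We show that this can happen in only three ways (Lemma~\ref{lma:structure}).
In the first, the non-edges are essentially the zero-sum triples of a labelling by $\mathbb Z_2^2$; this is Pikhurko's construction.
The second is its analogue for~$\mathbb Z_4$.
The third is quasirandom: the vertices are split into halves $C$ and~$D$, and every vertex of $D$ has its own complete bipartite link graph on~$C$.
This classification leads to the following plan.

\begin{alg}\hfill
\begin{itemize}
\item[1.] Split the typical tetrahedra into components. If there is more than one, identify which of the three structures occurs.
\item[2.] Use the exact codegree to find disjoint short squared paths between the components.
\item[3.] Join these paths into a squared cycle of bounded length which meets the divisibility conditions.
\item[4.] Extend this cycle to a spanning one by absorption.
\end{itemize}
\end{alg}

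Step 4 is the same in all cases.
It uses the absorption technique of~\cite{RRS1} and a form of the closeness relation of~\cite{LM}.
In Step 1 we colour edges by components and study the coloured link graphs.
This idea is taken from~\cite{BLM}, where properly coloured $4$-cycles are excluded from the links at codegree above $7n/9$.

\section{Layout of the paper and preliminaries}\label{sec:prelim}

In this section we pass to a limit of counterexamples and define its components.
Section~\ref{sec:absorb} contains the absorption lemma, and Section~\ref{sec:lower} the lower bound.
In Section~\ref{sec:main} we deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:path} from two lemmas, which correspond to Steps 1 and~2.
These are proved in Sections~\ref{sec:structure} and~\ref{sec:exact}.

\subsection{Notation and quoted results}

Let $N(xy)$ be the set of $z$ with $xyz\in H$, and let $\nN(xy)=V\setminus N(xy)$.
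For an edge~$e$, let $K(e)$ be the set of vertices which extend $e$ to a tetrahedron.
The \emph{link} $L_x$ is the graph of pairs $yz$ with $xyz\in H$.

We use the weak hypergraph regularity lemma~\cite{Chung} and the following results.
\begin{itemize}
\item[(T1)] For all $d>0$ and $m$, every large $4$-partite $4$-graph with parts of size $s$ and at least $ds^4$ edges contains a complete $4$-partite subgraph with parts of size~$m$ (Erd\H os~\cite{Erd}).
\item[(T2)] The Tur\'an density of $K_4^3$ is less than $0.6$ (Chung and Lu~\cite{CL}).
\item[(T3)] For all $\gamma>0$, every $3$-graph of large order $s$ and minimum codegree at least $(0.74+\gamma)s$ contains $K_5^3$ (Balogh, Clemen and Lidick\'y~\cite{BCL}).
\end{itemize}

\subsection{Generic vertices}

Suppose that $h(n)>\lfloor 3n/4\rfloor$ for infinitely many~$n$.
Outside Section~\ref{sec:lower}, $H$ denotes a non-principal ultraproduct of counterexamples of increasing order, $V$ is its vertex set and $n=|V|$.
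By \L o\'s's theorem, finite combinatorial arguments apply to internal sets, and it suffices to construct an internal squared Hamilton cycle in~$H$.
The word `finite' has its standard meaning, and $o(1)$ denotes an infinitesimal.
Put $k=\lceil n/4\rceil-2$. Then
\begin{equation}\label{eqn:k}
\text{every pair lies in at most $k$ non-edges, and } n\ge4k+5.
\end{equation}

Let $\mu$ be the Loeb probability measure on the $\sigma$-algebra generated by the internal subsets of~$V^j$.
We use three standard facts; see~\cite{ES,GT}.
Fubini's theorem holds.
Every measurable set differs from an internal set by a null set.
An internal set covered by countably many internal sets is covered by finitely many of them (\emph{saturation}).
By~\eqref{eqn:k}, all pairs $xy$ and all edges $e$ satisfy
\begin{equation}\label{eqn:quarter}
\mu(\nN(xy))\le1/4\qquad\text{and}\qquad\mu(K(e))\ge1/4.
\end{equation}

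Fix a countable list of measurable relations, containing equality and the edge relation.
The classes and partitions constructed below are added to the list as they appear.
Let $S\subseteq V$ be finite.
A set is \emph{definable over $S$} if it is obtained from the list by finitely many of the following operations: Boolean operations; adding, permuting or identifying coordinates; fixing a coordinate at an element of~$S$; and passing from $E$ to $\{a:\mu(\{b:(a,b)\in E\})>r\}$ with $r$ rational.
There are countably many such sets.
A tuple is \emph{generic over $S$} if it lies in no null set definable over~$S$. We omit $S$ when it is empty.
Almost every tuple is generic over~$S$, and the following facts follow from the definition and Fubini's theorem.
\begin{itemize}
\item[(G1)] A tuple $(a,b)$ is generic over $S$ if and only if $a$ is generic over $S$ and $b$ is generic over $S\cup a$.
\item[(G2)] A set definable over $S$ has positive measure if and only if it contains a tuple generic over~$S$.
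\item[(G3)] If $E\subseteq E'$ up to a null set, both are definable over~$S$, and $E'\setminus E$ contains a vertex generic over~$S$, then $\mu(E)<\mu(E')$.
\end{itemize}
Suppose that $x$ is generic over~$S$.
By (G2), there is a vertex $x'$, generic over all vertices named so far, which shares with $x$ any finitely many given properties definable over~$S$.
We call $x'$ a \emph{duplicate} of~$x$.
The shared properties always include which triples with two vertices of $S$ are edges, and the colours of these edges when they are coloured.
Repeated duplication turns a generic configuration into a generic blow-up of it.

We adopt two conventions.
\emph{A newly chosen vertex is generic over all vertices named before it, unless it is said to be arbitrary or is obtained by counting.
Inclusions and equalities between measurable sets hold up to null sets.}

\subsection{Components}

Let $\mathcal T\subseteq V^4$ be the set of ordered tetrahedra.
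A measurable set $S\subseteq\mathcal T$ is \emph{invariant} if, for almost every pair of members of $\mathcal T$ differing in one coordinate, both or neither lie in~$S$.
If $T\in S$ and the concatenation $TT'$ is a generic squared path, then $T'\in S$, since we may replace the coordinates one at a time.
By~\eqref{eqn:quarter}, a non-null invariant set therefore has measure at least~$4^{-4}$.
So $\mathcal T$ splits into finitely many minimal non-null invariant sets, which we take to be internal and call \emph{classes}.

Permuting coordinates permutes the classes.
The union of an orbit is a \emph{component}, and a component is \emph{flexible} if it is a single class.
All generic tetrahedra through a given generic edge lie in one component, and we assign the edge to that component.

\begin{lma}\label{lma:connect}
Let $S$ be a class and let $T\in S$ be generic.
For almost every $T'\in S$ there is a finite $i$ such that $TT_1\cdots T_iT'$ is a squared path for a set of $(T_1,\dots,T_i)\in S^i$ of positive measure.
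The same holds for paths from $T'$ to~$T$.
\end{lma}

\begin{proof}
Let $g$ be the indicator function of the set of $T'$ with the stated property.
This is a non-null subset of~$S$.
Let $E_j$ be the orthogonal projection on $L^2(\mathcal T)$ which averages over the $j$th coordinate.
A path can be prolonged by any generic tetrahedron that may follow it, so $E_1E_2E_3E_4g\ge g$.
An orthogonal projection strictly decreases the norm of any vector that it does not fix.
Hence $E_4$, $E_3$, $E_2$ and $E_1$ in turn fix~$g$.
So our set is invariant and equals~$S$.
The second assertion is symmetric.
\end{proof}

In particular, any two disjoint generic members of a class are joined by a finite squared path avoiding any given finite set of other vertices.
A \emph{socket} is a generic squared path $TT'T''$ on twelve vertices.
It belongs to the class and component of~$T$.

\begin{prp}\label{prp:flex}
\begin{itemize}
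\item[\rm(i)] $H$ contains a generic $K_5^3$, and every component containing one is flexible.
\item[\rm(ii)] Any two disjoint generic ordered edges of a flexible component are the ends of a finite squared path which contains a socket of that component and has any prescribed order modulo~$4$. Its other vertices can be chosen generic over any finite set.
\end{itemize}
\end{prp}

\begin{proof}
By~\eqref{eqn:quarter} and (T3), a large finite random set contains a $K_5^3$ with positive probability.
In a generic $K_5^3$, the moves $abcd\to ebcd\to eacd\to bacd$ transpose any two coordinates within a class. This proves~(i).
For~(ii), choose a socket.
Extend both edges by at least four generic vertices, choosing the numbers so as to fix the residue.
Then join the two end tetrahedra to the socket by Lemma~\ref{lma:connect}.
\end{proof}

\section{The absorption lemma}\label{sec:absorb}

An arbitrary vertex $v$ is \emph{close} to $v^*$ if there are vertices $v=v_0,v_1,\dots,v_l=v^*$ and edges $e_1,\dots,e_l$ such that $v_{i-1},v_i\in K(e_i)$ for all~$i$, and $(e_1,v_1,\dots,e_l,v_l)$ is generic over~$v$.
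We call an internal set $A$ a \emph{parity set} if
\begin{itemize}
\item either $A=\emptyset$, or $\mu(A)=1/4$ and the values of $|T\cap A|$ on generic tetrahedra $T$ are exactly $0$ and~$2$; and
\item every $v\in V$ is close to every vertex which is generic over $v$ and lies on the same side of the partition $\{A,V\setminus A\}$.
\end{itemize}

\begin{lma}[Absorption lemma]\label{lma:absorb}
Let $A$ be a parity set.
Let $Z$ be a finite squared cycle containing disjoint sockets, one for each component.
If $4$ divides $|V\setminus V(Z)|$ and $|A\setminus V(Z)|$ is even, then $H$ has a squared Hamilton cycle.
\end{lma}

\begin{proof}
We use only the classes of the sockets.
Every generic tetrahedron has an ordering in one of them.
After deleting a null set, we may assume that all their members meet $A$ in an even number of vertices.

Call a member $T$ of such a class $S$ \emph{$j$-good} if, for more than two thirds of all $T'\in S$, there is an $i\le j$ for which at least $n^{4i}/j$ tuples in $S^i$ join $T$ to~$T'$, and the same holds for paths from $T'$ to~$T$.
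This condition is internal.
By Lemma~\ref{lma:connect}, every generic $T\in S$ is $j$-good for all large finite~$j$.
By joining through a common~$T'$, we obtain a constant $\eta_j>0$ such that
\begin{equation}\label{eqn:join}
\parbox{0.82\textwidth}{any two disjoint $j$-good members of $S$ are joined by at least $\eta_jn^{4i}$ tuples in $S^i$, for some $1\le i\le2j+1$.}
\end{equation}

A \emph{piece} is a squared path $T_1\cdots T_l$ with all $T_i$ in one socket class. It is $j$-good if all $T_i$ are.
A $4$-set $I$ is \emph{admissible} if $|I\cap A|\in\{0,2\}$.
An \emph{absorber} for $I$ is a family of disjoint pieces avoiding~$I$, whose vertices together with $I$ can be rearranged into squared paths with the same first and last tetrahedra.
Our absorbers combine vertex exchanges with a removable middle block, in the manner of~\cite{PRRRSS}.

\begin{clm}\label{clm:absorbers}
There is a finite $j$ such that every admissible $4$-set has, for some $i\le j$, at least $n^i/j$ absorbers of order $i$ consisting of $j$-good pieces.
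\end{clm}

\begin{proof}[Proof of claim]
Let $I$ be an arbitrary admissible set.
Choose a tetrahedron $T$ in a socket class with $|T\cap A|=|I\cap A|$.
By duplication, there is a piece $T'TT''$ such that $T'T''$ is also a piece.
Match $I$ with $T$ so that matched vertices are close, and choose the four witnessing sequences one after another.

Consider a step $v_{s-1},e_s,v_s$ in one of these sequences.
Order $e_s\cup v_s$ so that it lies in a socket class, and duplicate its vertices.
This gives a piece of order $12$ with $v_s$ in its middle tetrahedron, which remains a squared path when $v_s$ is replaced by~$v_{s-1}$.
These pieces and $T'T''$ form an absorber for~$I$.
Indeed, making all the replacements uses up $I$ and frees~$T$, which we insert between $T'$ and~$T''$.

This absorber is generic over~$I$.
By (G2), the claim holds for $I$ with some~$j$.
By saturation, one $j$ works for all~$I$.
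\end{proof}

The next claim uses (T2) to rule out space barriers, an idea from~\cite{KM}.

\begin{clm}\label{clm:cover}
For every $\eps>0$ there is a finite $j'$ with the following property.
For every finite $m$ and every internal $U$ with $\mu(U)\ge0.99$, all but $\eps n$ vertices of $U$ can be covered by disjoint $j'$-good pieces of order $4m$ inside~$U$.
\end{clm}

\begin{proof}[Proof of claim]
Let $\xi=\min\{\eps,1\}/10$.
Given an internal ordering of~$U$, let $U_t$ consist of its first $\lceil t|U|\rceil$ vertices.
Every pair has at most $0.253|U|$ non-neighbours.
Hence there is a constant $c=c(\xi)>0$ such that at least $cn^4$ tetrahedra have an ordering in $U_\xi\times U_\xi\times U_{0.26}\times U_{0.76}$, and at least $cn^4$ lie in~$U_{0.7}$.
The first bound is greedy.
The second follows from (T2) and supersaturation, as $H[U_{0.7}]$ has density above $0.63$.

Choose $j'$ so that all but $cn^4/3$ tetrahedra have a $j'$-good ordering.
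Let $J$ be the $4$-graph on $U$ formed by those which do.
Apply the weak regularity lemma to~$J$.
Let $\mathcal R$ be the reduced $4$-graph of $\xi'$-regular quadruples of density at least~$d$, where $\xi'\ll d\ll c,\xi$.
All but $cn^4/3$ edges of $J$ lie over edges of~$\mathcal R$.

Take a fractional vertex cover of $\mathcal R$ with values in $[0,1]$.
Give each vertex of $U$ the weight of its cluster, and give exceptional vertices weight zero.
Order $U$ by increasing weight, and let $w_t$ be the largest weight in~$U_t$.
Both kinds of tetrahedra above occur over edges of~$\mathcal R$, so $2w_\xi+w_{0.26}+w_{0.76}\ge1$ and $4w_{0.7}\ge1$.
The average weight is therefore at least
\begin{multline*}
(0.26-\xi)w_\xi+0.44w_{0.26}+0.06w_{0.7}+0.24w_{0.76}\\
\ge0.24(2w_\xi+w_{0.26}+w_{0.76})+0.04w_{0.7}-\xi\ge1/4-\xi.
\end{multline*}
By duality, $\mathcal R$ has a fractional matching $\omega$ of size at least $(1/4-\xi)|V(\mathcal R)|$.

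For each edge $e$ of~$\mathcal R$, greedily cover a proportion $(1-\xi)\omega(e)-o(1)$ of each of its clusters by pieces.
At every stage, the unused parts of the four clusters span density at least $d/2$.
A positive proportion of these edges are $j'$-good with the same order of clusters and in the same class, so (T1) supplies the next piece.
At most $6\xi n$ vertices remain uncovered.
\end{proof}

Take $j$ from Claim~\ref{clm:absorbers} and constants $\rho\ll\beta\ll\alpha\ll\eta_j,1/j$.
Take $j'\ge j$ from Claim~\ref{clm:cover} with $\eps=\rho/10$.
We may assume that the sockets are $j$-good.
Let $Y\subseteq V\setminus V(Z)$ be a random set of size $\lfloor\rho n\rfloor$.
By concentration, we may assume that $|Y\cap A|\le0.26|Y|$, and that~\eqref{eqn:join} holds for $j'$ with tuples inside $Y$ and a smaller positive constant.

For each $i\le j$, select every family of disjoint $j$-good pieces of total order $i$ outside $Y\cup V(Z)$ independently with probability $\alpha n^{1-i}$.
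With positive probability, $O_j(\alpha n)$ families are selected, $O_j(\alpha^2n)$ pairs of them intersect, and every admissible set has at least $\alpha n/(4j)$ selected absorbers.
Delete the intersecting families.
Every admissible set still has at least $\beta n$ absorbers.
By~\eqref{eqn:join}, we can greedily insert all remaining pieces between the first two tetrahedra of the appropriate sockets, avoiding~$Y$.
The resulting cycle and $Y$ together have fewer than $n/100$ vertices.

Apply Claim~\ref{clm:cover} to the other vertices, with $m$ large in terms of all previous constants.
Insert the resulting pieces between the last two tetrahedra of the sockets, making the connections inside~$Y$.
There are at most $n/m$ pieces, so this can be done greedily and uses at most $|Y|/10$ vertices of~$Y$.

Let $W$ be the set of uncovered vertices.
Then $|W|\le2\rho n$ and $|W\cap A|\le|W|/2$.
Everything added to $Z$ is a union of tetrahedra meeting $A$ evenly, so $4$ divides $|W|$ and $|W\cap A|$ is even.
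Partition $W$ into admissible sets and absorb each with a different absorber.
\end{proof}

\section{A lower bound on $h(n)$}\label{sec:lower}

We add a Latin square to Pikhurko's construction~\cite{Pik}.

\begin{prp}\label{prp:lower}
For every large $n$, there is a $3$-graph of order $n$ and minimum codegree at least $\lceil 3n/4\rceil-2$ with no spanning squared path.
Moreover, $h(n)\ge\lfloor 3n/4\rfloor$.
\end{prp}

\begin{proof}
Let $s=\lfloor n/4\rfloor$.
Take a set $A_0$ of size $s$ and three copies $A_1,A_2,A_3$ of $\mathbb Z_{s+1}$.
The non-edges are
\begin{itemize}
\item[(a)] the triples inside $A_0$,
\item[(b)] the triples with one vertex in $A_0$ and two in the same $A_i$, where $i\ge1$, and
\item[(c)] the triples $(x,y,z)\in A_1\times A_2\times A_3$ with $x+y+z\ne0$.
\end{itemize}
Delete $4s+3-n\le3$ vertices.
Each pair lies in at most $s$ non-edges, so the minimum codegree is at least $n-2-s=\lceil 3n/4\rceil-2$.

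Two edges in $A_1\times A_2\times A_3$ share at most one vertex.
So a tetrahedron avoiding $A_0$ meets at most two parts, while a tetrahedron meeting $A_0$ has at most one vertex in each other part.
Tetrahedra of these two kinds have no common face.
Hence all tetrahedra of a spanning squared path meet~$A_0$.
Any five consecutive vertices then include two from~$A_0$, since otherwise two edges in $A_1\times A_2\times A_3$ would share a pair.
This gives $s\ge2\lfloor n/5\rfloor$, which is false.

Now take this example on $n-1$ vertices and add a vertex forming an edge with every pair.
There is no squared Hamilton cycle, and the minimum codegree is at least $\lceil 3(n-1)/4\rceil-1=\lfloor 3n/4\rfloor-1$.
\end{proof}

\section{Squared Hamilton cycles}\label{sec:main}

We return to the ultraproduct~$H$. The following lemma is Step~1 of the algorithm.

\begin{lma}\label{lma:structure}
Suppose that $H$ has more than one component.
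Then it has exactly two, called blue and red, and one of the following describes its generic triples.
\begin{itemize}
\item[\rm(a)] $V$ is partitioned into sets $A_0,\dots,A_3$ of measure $1/4$, indexed by $\mathbb Z_2^2$.
A triple not inside $A_0$ is a non-edge if and only if its indices sum to zero.
The blue edges are those avoiding~$A_0$.
\item[\rm(b)] The same holds with $\mathbb Z_4$ in place of $\mathbb Z_2^2$, except that the blue edges are those which meet $A_2$ and avoid~$A_0$.
\item[\rm(c)] $V$ is partitioned into sets $C$ and $D$ of measure $1/2$.
Each generic $u\in D$ splits $C$ into two \emph{sides} of measure $1/4$, and each generic pair in $C$ is separated by half of~$D$.
A triple not inside $D$ is a non-edge if and only if it consists of some $u\in D$ and two vertices on the same side of~$u$.
The blue edges are those inside~$C$.
\end{itemize}
\end{lma}

We take the parts to be internal.
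In case~(c), let $\sigma_u:C\to\{\pm1\}$ record the sides of~$u$.
For every measurable $F\subseteq C$, Fubini's theorem gives $\int_D(\int_F\sigma_u)^2\,d\mu(u)=0$. Hence
\begin{equation}\label{eqn:halves}
\text{a vertex $u\in D$ generic over $S$ halves every subset of $C$ definable over $S$.}
\end{equation}

Call an arbitrary vertex $v$ a \emph{hub} if there are $y,z,w,w'$, generic over~$v$, such that $wyz$ is red, $w'yz$ is blue and $v\in K(wyz)\cap K(w'yz)$.
The next lemma is the only place where the exact bound~\eqref{eqn:k} is needed.

\begin{lma}\label{lma:exact}
Suppose that $H$ has two components and at most one hub.
Let $X\subseteq V$ be finite.
Then the colouring of the generic edges does not extend to a red--blue colouring of all edges of $H-X$ in which every tetrahedron is monochromatic.
\end{lma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prp:lower}, it suffices to find $A$ and $Z$ as in Lemma~\ref{lma:absorb}.
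Call $H$ \emph{special} if Lemma~\ref{lma:structure}(a) holds and $A_0$ contains no generic edge.

\smallskip\noindent\textbf{Flexibility.}
Every component is flexible, except for the red component when $H$ is special.
By Proposition~\ref{prp:flex}(i), we only need to find a generic $K_5^3$ in each colour when there are two components.
A blue one lies inside $A_2$ or~$C$.
In case~(a), a red one consists of an edge in~$A_0$, a vertex of $A_1$ and a vertex of~$A_2$.
In case~(b), there is one inside~$A_1$.
In case~(c), take an edge inside~$D$, which exists by~\eqref{eqn:quarter}.
By~\eqref{eqn:halves}, some pair in $C$ is separated by all three of its vertices.

\smallskip\noindent\textbf{The parity set.}
Every vertex $v$ is close to some generic vertex $v_1$ in one step.
If $H$ is not special, then some flexible component has a generic tetrahedron through every generic vertex; when there are two components, this is the red one.
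Given $v^*$, use Lemma~\ref{lma:connect} to join tetrahedra with first coordinates $v_1$ and~$v^*$.
The first coordinates along this path show that $v$ is close to~$v^*$.
So $A=\emptyset$ is a parity set.

If $H$ is special, let $A$ be the set of $v$ for which at least half of the edges $e$ with $v\in K(e)$ satisfy $|e\cap A_0|=1$.
Generic tetrahedra meet $A_0$ in $0$ or $2$ vertices.
So $A$ and $A_0$ differ by a null set, and $v_1$ can be chosen on the same side as~$v$.
Any two generic vertices on one side are close in one step.
Thus $A$ is a parity set.

\smallskip\noindent\textbf{Bridges.}
Suppose that there are two components.
The \emph{mode} of a generic ordered edge $xyz$ is its colour, with one exception.
If $H$ is special and the edge is red, then its mode is \emph{spaced} when both or neither of $x,z$ lie in~$A_0$, and \emph{paired} otherwise.
Modes are preserved by reversal and along generic squared paths.
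A \emph{bridge} is a finite squared path whose first and last edges are each generic and have different modes.

If $v$ is a hub, then duplicating $y$ and $z$ gives a bridge $y\,w\,z\,v\,y'\,w'\,z'$.
When $H$ is special we have $w\in A_0$, so its red end is spaced.
Thus two hubs give two disjoint bridges from blue to red, with spaced red ends if $H$ is special.

Suppose instead that there is at most one hub.
Let $\mathsf M$ be the blue mode or, if $H$ is special, the spaced mode.
We claim that every finite set $X$ is avoided by a bridge with an end of mode~$\mathsf M$.
Suppose not.
Extend each ordered edge $xyz$ of $H-X$, generic or not, to a squared path $xyzt_1t_2t_3$ by generic vertices.
Put $f(x,y,z)=1$ if $t_1t_2t_3$ has mode~$\mathsf M$, and $f(x,y,z)=0$ otherwise.
By (G2), the same value is given by an extension avoiding any given finite set.
Extending an edge $xyz$ or a tetrahedron $xyzw$ in both directions cannot produce a bridge of the required kind. Hence
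\[
f(x,y,z)=f(z,y,x)=f(y,z,w).
\]
So within a tetrahedron, $f(x,y,z)$ depends only on the partition $\{xz,yw\}$.
Therefore $f(x,y,z)+f(y,z,x)+f(z,x,y)$ takes the same value on all four faces.
On generic edges, this sum vanishes on exactly one of the two colours.
Colouring each edge according to whether its sum vanishes contradicts Lemma~\ref{lma:exact}.
This proves the claim.

We therefore have two disjoint bridges with a blue end.
If $H$ is special, we have two more with a spaced end, and all four are disjoint.
These four include two blue--spaced bridges, or one bridge for each pair of modes, or two blue--paired and two paired--spaced bridges.
So in all cases, some disjoint bridges form a closed walk on the modes which visits blue and red, and which visits the spaced mode if $H$ is special.

\smallskip\noindent\textbf{The cycle $Z$.}
If there is one component, close a socket into a cycle of order congruent to $n$ modulo $4$ by Proposition~\ref{prp:flex}(ii).
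If there are two and $H$ is not special, join the ends of the two bridges in the same way.

Finally, let $H$ be special.
A sequence of generic vertices gives a red squared path provided that any four consecutive terms include two from $A_0$ and two from distinct other parts.
So any two disjoint spaced edges are joined by a long path whose vertices alternate between $A_0$ and its complement.
Any two disjoint paired edges are joined by a path which alternates in blocks of two.
Join the red ends of consecutive bridges in this way, including a socket.
A spaced segment can be lengthened by two vertices, exactly one of them in~$A$.
So we can make the number of unused vertices of $A$ even.
Now join the two blue ends by Proposition~\ref{prp:flex}(ii).
This uses no further vertex of~$A$, and it lets us arrange that $4$ divides $|V\setminus V(Z)|$.

In each case Lemma~\ref{lma:absorb} gives a squared Hamilton cycle, contrary to the choice of~$H$.
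\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:path}]
Add a vertex forming an edge with every pair.
The minimum codegree becomes at least $\lceil 3n/4\rceil=\lfloor 3(n+1)/4\rfloor$.
Apply Theorem~\ref{thm:main} and delete the new vertex.
The bound is sharp by Proposition~\ref{prp:lower}.
\end{proof}

\section{Proof of Lemma~\ref{lma:structure}}\label{sec:structure}

Colour the edges of one component blue and the others red, so that every generic tetrahedron is monochromatic.
We use only this property and the fact that both colours occur, so the colours may be interchanged.
Throughout this section, the vertices named in an argument form a generic tuple.

Fix a vertex $x$ and give $yz\in L_x$ the colour of~$xyz$.
Write $R(y)$ and $B(y)$ for the red and blue neighbourhoods of $y$ in~$L_x$, and put $\nN(y)=\nN(xy)$.
For $yz\in L_x$, let $W(yz)$ be the set of $v$ such that $vyz$ is a triangle of $L_x$ using both colours.
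Then $W(yz)\subseteq\nN(yz)$, so $\mu(W(yz))\le1/4$.
If $yz$ is red, then
\begin{equation}\label{eqn:basic}
\mu(R(y)\cap R(z))\ge1/4\qquad\text{and}\qquad B(y)\subseteq\nN(z)\cup W(yz).
\end{equation}
The same holds with the colours interchanged.

Partition $V$ into $P=P(x)$, $Q=Q(x)$ and $M=M(x)$, where $P$ consists of the vertices with null blue neighbourhood and $Q$ of those with null red neighbourhood.
For $y\in M$, the numbers $\mu(R(y))$ and $\mu(B(y))$ lie in $[1/4,1/2]$ by~\eqref{eqn:basic}, and their sum is at least $3/4$. So
\begin{equation}\label{eqn:product}
\mu(R(y))\,\mu(B(y))\ge1/8,
\end{equation}
with equality only if they are $1/4$ and $1/2$ in some order.

We first show that links have no alternating cycles.
If $P$ and $Q$ are both non-null for some~$x$, this leads to (a) or~(b).
Otherwise a counting argument leads to~(c).

\subsection{Alternating cycles}

\begin{lma}\label{lma:alt}
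There is no closed walk in $L_x$ whose edges alternate in colour and whose distinct vertices form a tuple generic over~$x$.
\end{lma}

\begin{proof}
Take a shortest such walk $v_1\cdots v_{2s}$, with $v_iv_{i+1}$ red for odd~$i$.
By duplication, we may assume that its vertices are distinct.
Call the pairs $xv_i$ \emph{spokes} and the pairs $v_iv_{i+1}$ \emph{rims}.
A vertex $v$ \emph{misses} a pair if it does not form an edge with it.

No generic $v$ extends both a red triple $xv_jv_{j+1}$ and a blue triple $xv_{i-1}v_i$ to tetrahedra, since $v\,v_iv_{i+1}\cdots v_j$ would be a shorter closed alternating walk.
Triples of the same colour share no pair, so $v$ misses at least $s$ of the $4s$ spokes and rims.
By~\eqref{eqn:quarter}, the average number missed is at most~$s$.
Hence every generic $v$ misses exactly $s$ of them, and each is missed by a set of measure exactly $1/4$.

Let $v$ be a duplicate of~$v_1$.
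By minimality, $v$ misses the $s-2$ spokes $xv_4,xv_6,\dots,xv_{2s-2}$.
As $xvv_2$ is red and $xvv_{2s}$ is blue, $v$ also misses a pair from each of
\[
\{xv_1,v_1v_2,v_{2s}v_1\},\qquad\{xv_3,v_2v_3\},\qquad\{xv_{2s-1},v_{2s-1}v_{2s}\}.
\]
If $s\ge3$, this makes $s+1$ pairs.
So $s=2$, and $v$ misses $xv_3$ but neither $v_2v_3$ nor $v_3v_4$.
By symmetry, every generic alternating $4$-cycle in a link has the following property:
\begin{equation}\label{eqn:C4}
\text{its vertices span a tetrahedron, and its diagonals are not in the link.}
\end{equation}

We need one more observation.
Suppose that $v$ misses $v_1v_2$.
It misses just one other pair, so it extends one of the two blue triples.
Hence the other missed pair lies in $xv_3v_4$.

Let $x'$ be a duplicate of~$x$. All of the above applies to $x'$ as well.
Since $x'$ misses no rim, it misses exactly two spokes~$xv_i$.
By symmetry, the set of their indices is $\{3,4\}$ or $\{1,3\}$.
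In both cases we show that
\begin{equation}\label{eqn:incl}
\nN(v_1v_2)\subseteq\nN(xx').
\end{equation}
This is a contradiction.
Indeed, $\mu(\nN(v_1v_2))=1/4$ and $v_3\in\nN(xx')\setminus\nN(v_1v_2)$, so $\mu(\nN(xx'))>1/4$ by~(G3).

Let $v\in\nN(v_1v_2)$.
To prove~\eqref{eqn:incl}, it suffices to find $i$ such that $xx'v_i$ is red, both $vxv_i$ and $vx'v_i$ are edges, and one of these two is blue.
If the indices are $\{3,4\}$, then $xx'v_1v_2$ is a red tetrahedron, and the observation gives such an $i\in\{1,2\}$.

Suppose that the indices are $\{1,3\}$.
If $xx'v_2$ and $xx'v_4$ had different colours, then $x'$ could replace $v_1$ or $v_3$ in the alternating cycle of~$L_x$.
Then~\eqref{eqn:C4} would give $x'v_2v_4\in H$, whereas~\eqref{eqn:C4} for $L_{x'}$ gives $x'v_2v_4\notin H$.
So they have the same colour.
We may assume that it is red, by interchanging $v_2$ with $v_4$ and red with blue.
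If $v$ misses both $xv_3$ and $x'v_3$, take $i=4$.
Otherwise take $i=2$.
\end{proof}

\begin{cor}\label{cor:first}
Let $U$ be a non-null set definable over~$x$, and suppose that $\mu(R(y)\cap U)>0$ for all generic $y\in U$.
Then for every $\eps>0$, some generic $y\in U$ has $\mu(B(y)\cap U)<\eps$.
\end{cor}

\begin{proof}
Suppose not, and sample a large finite number $s$ of vertices from~$U$.
With positive probability, each has more than $\eps s/2$ blue neighbours in the sample, and fewer than $\eps s/2$ have no red neighbour in the sample.
Delete the latter.
Every remaining vertex meets both colours, so there is a closed alternating walk, contrary to Lemma~\ref{lma:alt}.
\end{proof}

\subsection{The two algebraic structures}

\begin{lma}\label{lma:algebraic}
If $P(x)$ and $Q(x)$ are both non-null for some generic~$x$, then the generic edges of $H$ are as in Lemma~\ref{lma:structure}(a) or~(b).
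\end{lma}

\begin{proof}
In this proof, $u,u'$ lie in~$P$, $w,w'$ lie in~$Q$, and $y,y',y''$ lie in~$M$.
No edge of $L_x$ joins $P$ to~$Q$, so $p=\mu(P)$ and $q=\mu(Q)$ are at most $1/4$.
Inside~$M$, every vertex has red degree at least $1/4-p$ and blue degree at least $1/4-q$.
By Corollary~\ref{cor:first}, we may assume that $p=1/4$.

We claim that, after possibly interchanging colours, there is a blue edge $yy'$ with $P\subseteq R(y)\cap R(y')$.
If $q=1/4$, then both $P$ and $Q$ are complete to~$M$, and any edge inside $M$ will do.
Suppose that $q<1/4$.
Let $M_2$ be the set of vertices of $M$ with positive red degree in~$M$, and let $M_1=M\setminus M_2$.
So $R(y)=P$ for $y\in M_1$.
Some $z\in M$ has $\mu(B(z)\cap M_2)<1/4-q$; this is trivial if $M_2$ is null and follows from Corollary~\ref{cor:first} otherwise.
By~\eqref{eqn:basic}, we can choose $y\in B(z)\cap M_1$ and then $y'\in B(z)\cap B(y)\cap M_1$.
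This proves the claim.
Since $P\subseteq W(yy')$, we have $P=\nN(yy')$.

\begin{clm}
There is no red edge of $L_x$ inside $M$.
\end{clm}

\begin{proof}[Proof of claim]
Suppose that $zz'$ is one, and choose $u$ and~$w$.
Take four duplicates $x_1,\dots,x_4$ of $x$ over $y,y',z,z',u,w$, such that $P(x_i)=\nN(x_iw)=\nN(yy')=P$, $u\in P(x_i)$ and $w\in Q(x_i)$.
As $x_jyy'\in H$, we have $x_j\notin\nN(x_iw)$ for $i\ne j$. So $x_ix_jw$ is a blue edge.

Suppose that $x_ix_ju$ is an edge, necessarily red.
A vertex $t$ outside
\[
P\cup\nN(x_iu)\cup\nN(x_ju)\cup\nN(x_ix_j)
\]
would extend both $x_ix_ju$ and $x_ix_jw$ to tetrahedra, which is impossible.
So these four sets partition $V$ into parts of measure $1/4$.
This cannot happen for all $i\ne j$, since $P$ and the sets $\nN(x_iu)$ would be five disjoint sets of measure $1/4$.
We may therefore assume that $x_1x_2u\notin H$, so $\nN(x_1x_2)\cap P$ is non-null.
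The same argument now shows that $x_1x_2u'\notin H$ for every generic~$u'$.
Hence $\nN(x_1x_2)=P$.
But then $x_1x_2zz'$ is a red tetrahedron and $x_1x_2zw$ is a blue one, and they share a face.
\end{proof}

Thus $R(y)=P$ and $\mu(B(y))=1/2$ for all~$y$.
By~\eqref{eqn:basic}, $B(y)$ is the disjoint union of $\nN(u)$ and $W(uy)$.
Since $u$ is complete to~$M$, we get $\nN(u)=Q$ and $q=1/4$.
So $\Gamma=L_x[M]$ is a blue graph of degree $1/4$ on a set of measure $1/2$.
Writing $\Gamma(y)$ for its neighbourhoods, we have
\begin{equation}\label{eqn:Gamma}
\nN(uy)=\Gamma(y),\qquad\text{and}\qquad\nN(yy')=P\ \text{ for } yy'\in\Gamma.
\end{equation}
The tetrahedron $xuu'y$ shows that $uu'y$ is red.
If $yy''\notin\Gamma$, then the tetrahedron $uu'yy''$ shows that $uyy''$ is red.

Next we determine~$\Gamma$.
A triangle of $\Gamma$ forms a tetrahedron with~$x$, so it is a blue edge of~$H$.
An induced path $yy'y''$ of $\Gamma$ is a red edge of~$H$.
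Otherwise $yy''t$ would be blue for all $t\in N(yy'')\setminus P$, a set of measure at least $1/2$.
But $uyy''$ is red, so all these $t$ lie in $\nN(uy)\cup\nN(uy'')=\Gamma(y)\cup\Gamma(y'')$.
This set has measure less than $1/2$, as $y'\in\Gamma(y)\cap\Gamma(y'')$.

By~\eqref{eqn:Gamma}, a triangle $yy't$ and an induced path $yy'y''$ would together span a tetrahedron using both colours.
So any two vertices of a triangle have the same neighbourhood in~$\Gamma$.
If $\Gamma$ has a triangle, it therefore consists of two cliques of measure $1/4$.
Otherwise, the neighbourhoods of two adjacent vertices partition~$M$, and $\Gamma$ is complete bipartite with parts of measure $1/4$.

It remains to consider triples meeting~$Q$.
The edge $uwy$ is red.
Otherwise, comparison with the red edges $uu'y$ would give $P\subseteq\nN(uw)$.
As $P=\nN(yy')$ for $y'\in\Gamma(y)$ and $x\in\nN(uw)\setminus\nN(yy')$, this contradicts (G3).

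Suppose that $wyy''\in H$ for some $yy''\notin\Gamma$.
The tetrahedron $uwyy''$ shows that this edge is red.
There is a $y'\in\Gamma(y)$ with $wy'y''\in H$: take a duplicate of $y$ in the clique case, and any neighbour of $y$ in the bipartite case.
Then $wyy'y''$ is a red tetrahedron which shares a face with the blue tetrahedron $xwyy'$.
This contradiction shows that $\nN(wy)=M\setminus\Gamma(y)$.
Now $xww'y$ is a blue tetrahedron while $uwy$ is red, so $uww'\notin H$.

Together with~\eqref{eqn:quarter} and~\eqref{eqn:Gamma}, this determines $\nN$ for every generic pair not inside~$P$.
Put $A_0=P$ and $A_2=Q$, and let $A_1,A_3$ be the two halves of~$M$.
We obtain (a) if $\Gamma$ consists of two cliques, and (b) if it is bipartite.
\end{proof}

\subsection{A counting inequality}

Call $(y,z,w)$ an \emph{open triple} of $L_x$ if $yz$ is red, $yw$ is blue and $zw\notin L_x$.
Let $\tau=\tau(x)$ be the measure of the set of open triples, and let $m=\mu(M)$.
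Neither number changes when the colours are interchanged.

\begin{lma}\label{lma:count}
Suppose that $Q$ is null. Then $\tau\le m/16$.
If equality holds and $m>0$, then $m\ge1/2$ and $\mu(\nN(u)\cap M)=1/4$ for every generic $u\in P$.
\end{lma}

\begin{proof}
Put $\delta=m-1/2$ and $\delta^+=\max\{\delta,0\}$.
For $u\in P$, let $t_u=\mu(\nN(u)\cap M)$.
For $a,b\in M$, define
\begin{align*}
P_a&=R(a)\cap P,& d(a,b)&=\mu(P_a\triangle P_b),\\
\gamma_a&=1/4-\mu(P\setminus P_a),& r_a&=\mu(R(a)\cap M).
\end{align*}
Then $\mu(\nN(a)\cap M)\le\gamma_a$ and $\mu(P_a)=1/4-\delta+\gamma_a$.
In particular, $|\gamma_a-\gamma_b|\le d(a,b)$.
Double integrals below are over ordered pairs in~$M$.

Every open triple has $y,w\in M$.
Those with $z\in P$ have measure $\frac12\iint_{\rm blue}d$.
We will show that those with $z\in M$ have measure at most
\begin{equation}\label{eqn:charge}
\frac12\iint_{\rm red}d+\frac12\iint_{\text{non-adjacent}}(d+\delta^+).
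\end{equation}

Consider an open triple $(y,z,w)$ inside~$M$. Put
\[
\ell=\mu(R(z)\cap B(w))>0,\qquad\lambda=d(z,w)+\delta^+,\qquad e=\mu(W(yw)\cap M).
\]
Since $P_y\cap P_w\subseteq W(yw)$, we have $\mu(P_y\cap P_w)\le1/4-e$. So
\begin{equation}\label{eqn:dyw}
d(y,z)+d(z,w)\ge d(y,w)\ge\gamma_y+\gamma_w+2e-2\delta.
\end{equation}
The sets $B(z)$, $R(z)\cap B(w)$ and $R(w)\cap M$ are disjoint subsets of~$M$, since a vertex of $B(z)\cap R(w)$ would complete an alternating $4$-cycle.
Their union lies in $\nN(y)\cup W(yz)\cup W(yw)$.
As $\mu(B(z))\ge1/4\ge\mu(W(yz))$, this gives the first of the inequalities
\[
\gamma_y+e\ge\ell+r_w,\qquad\gamma_w+e\ge r_y,\qquad\gamma_w+r_w\ge\delta,\qquad\gamma_w+d(z,w)\ge\gamma_z.
\]
The second holds as $R(y)\subseteq\nN(w)\cup W(yw)$, the third as $\mu(B(w))\le1/2$, and the fourth was noted above.
Substituting them into~\eqref{eqn:dyw}, we obtain
\begin{align}
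d(y,z)+\lambda&\ge\ell,\label{eqn:K1}\\
d(y,z)+2\lambda&\ge\max\{\gamma_y,\ell\}+\max\{\gamma_z,r_y\}.\label{eqn:K2}
\end{align}

Each such triple sends a charge $\lambda/\ell$ to the pair $zw$, and a charge $(1-\lambda/\ell)^+$ to the red edge~$yz$.
By Lemma~\ref{lma:alt}, a non-adjacent pair occurs as $(z,w)$ in at most one order, so it receives at most $d(z,w)+\delta^+$ in total.
To prove~\eqref{eqn:charge}, it remains to show that a red edge $yz$ receives at most $d=d(y,z)$.

The edge is charged by triples $(y,z,w_1)$ and $(z,y,w_2)$, where $w_1$ and $w_2$ range over sets of measure at most $\gamma_z$ and $\gamma_y$ respectively.
Let $\ell_i,\lambda_i$ be the parameters of these triples, and put
\[
\phi_1=\gamma_z(1-\lambda_1/\ell_1)^+,\qquad\phi_2=\gamma_y(1-\lambda_2/\ell_2)^+.
\]
It suffices to show that $\phi_1\le d$, $\phi_2\le d$ and $\phi_1+\phi_2\le d$, whenever these are defined.

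Suppose that $\phi_1>0$.
If $\gamma_z\le\ell_1$, then $\phi_1\le\ell_1-\lambda_1\le d$ by~\eqref{eqn:K1}.
Otherwise $\phi_1\le\gamma_z-\lambda_1\le\gamma_z+\ell_1-2\lambda_1\le d$ by~\eqref{eqn:K2}.
The same applies to~$\phi_2$.
Now suppose that both are positive.
Put $a=\max\{\gamma_y,\ell_1\}$, $b=\max\{\gamma_z,\ell_2\}$ and $\lambda_0=\min\{\lambda_1,\lambda_2\}$.
Since $\ell_1\le r_z$ and $\ell_2\le r_y$, inequality~\eqref{eqn:K2} for either triple gives $d+2\lambda_i\ge a+b$.
Therefore
\[
\phi_1+\phi_2\le b\Big(1-\frac{\lambda_0}a\Big)+a\Big(1-\frac{\lambda_0}b\Big)\le a+b-2\lambda_0\le d.
\]
This proves~\eqref{eqn:charge}.

Finally, $\frac12\iint d=\int_Pt_u(m-t_u)$ and $\int_M\gamma_a=m/4-\int_Pt_u$. Hence
\[
\tau\le\int_Pt_u\Big(m-\frac{\delta^+}2-t_u\Big)+\frac{\delta^+m}8.
\]
If $\delta\le0$, the right-hand side is at most $(1-m)m^2/4\le m/16$, and equality requires $m=0$, or $m=1/2$ and $t_u=1/4$.
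If $\delta>0$, the integrand is strictly increasing for $t_u\in[0,1/4]$ and equals $m/8$ at $t_u=1/4$.
So $\tau\le(1-m+\delta)m/8=m/16$, and equality requires $t_u=1/4$.
\end{proof}

\subsection{The quasirandom structure}

\begin{lma}\label{lma:random}
If one of $P(x)$ and $Q(x)$ is null for every generic~$x$, then the generic edges of $H$ are as in Lemma~\ref{lma:structure}(c).
\end{lma}

\begin{proof}
If $xyz$ is red and $xyw$ is blue, then $xzw$ or $yzw$ is a non-edge.
By symmetry, the measure of such quadruples is at most $2\int\tau(x)$.
By~\eqref{eqn:product}, it is at least $\int\mu(M(x))/8$.
So equality holds generically in both~\eqref{eqn:product} and Lemma~\ref{lma:count}.
Some generic $x$ has $m>0$, since otherwise every generic link, and hence~$H$, would be monochromatic.

Take any such~$x$, and name the colours so that $Q$ is null.
We have $\delta=m-1/2\ge0$.
Moreover, $P$ is a clique of~$L_x$, and
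\begin{equation}\label{eqn:inner}
\int_M\mu(\nN(y)\cap M)=\frac m4-\frac{1-m}4=\frac\delta2.
\end{equation}
Split $M$ into the set $M^+$ of vertices of blue degree $1/2$ and the set $M^-$ of vertices of blue degree $1/4$.
By~\eqref{eqn:basic},
\begin{equation}\label{eqn:minority}
\begin{aligned}
&\text{if $y\in M^+$ and $yz$ is red, then $R(y)\subseteq R(z)$ and $\nN(z)\subseteq B(y)$;}\\
&\text{if $y\in M^-$ and $yz$ is blue, then $B(y)\subseteq B(z)$ and $\nN(z)\subseteq R(y)$.}
\end{aligned}
\end{equation}
There is no red edge $yz$ inside~$M^+$.
Otherwise, five duplicates of $z$ would form a red clique in~$M^+$, and their non-neighbourhoods would be disjoint sets of measure $1/4$.
Likewise there is no blue edge inside~$M^-$.

\begin{clm}
$\delta=0$.
\end{clm}

\begin{proof}[Proof of claim]
Suppose that $\delta>0$.
Then $M^-$ is non-null, as otherwise the left-hand side of~\eqref{eqn:inner} would be $m\delta>\delta/2$.
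Let $M_1$ be the set of vertices of $M$ with red degree zero in~$M$.

For each $0<\eps<1/4$, there is a $z\in M^-$ such that $F=B(z)\cap M_1$ has measure greater than $1/4-\eps$.
This is clear if $M_1=M$.
Otherwise Corollary~\ref{cor:first} gives $z_0\in M\setminus M_1$ with $\mu(B(z_0)\setminus M_1)<\eps$.
If $z_0\in M^-$, take $z=z_0$.
If $z_0\in M^+$, take any $z\in R(z_0)\cap M$.
Then $z\in M^-$, and $z$ is joined in blue to $(B(z_0)\cap M_1)\setminus\nN(z)$.

Let $w\in F$.
Then $w\in M^+$, so $F'=M\setminus B(w)=\nN(w)\cap M$ has measure~$\delta$.
By~\eqref{eqn:minority}, $F'\subseteq R(z)$.
The set $F'$ does not depend on~$w$.
Indeed, if $P\subseteq R(z)$, then $F'=R(z)\cap M$, as both have measure~$\delta$.
Otherwise, fix $u\in P\cap\nN(z)$.
By~\eqref{eqn:minority}, $u$ is complete to $B(z)$ and $B(z)\subseteq B(w)$.
So $W(uw)=B(z)$, and~\eqref{eqn:basic} gives $B(w)=\nN(u)\cup B(z)$.

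Let $z'\in F'$.
By~\eqref{eqn:minority}, every vertex of $R(w)\subseteq P$ is adjacent to~$z'$.
So $R(z')$ contains both $R(w)$ and~$z$, and $z'\in M^-$ by (G3).
Hence $M^+\subseteq B(w)$.
As $z\in B(w)\setminus M^+$, we get $\mu(M^+)<1/2$.
On the other hand, $F$ and $B(z')$ are disjoint subsets of~$M^+$, so $\mu(M^+)>1/2-\eps$.
This is a contradiction for small~$\eps$.
\end{proof}

By~\eqref{eqn:inner}, every generic link using both colours is now covered by two cliques.
Suppose that $M^-$ is non-null.
Then so is~$M^+$, and a vertex $w\in M^+$ has $B(w)=M$.
Every pair $zz'$ in $M^-$ is red, so $wzz'\notin H$.
Thus $L_w$ uses both colours and has a non-null independent set, a contradiction.

So $C=M(x)$ is a blue clique of $L_x$ of measure $1/2$. Put $D=V\setminus C$.
For $y\in C$, the pair $xy$ has blue neighbourhood~$C$.
Applying what we have proved to~$L_y$, we see that $M(y)=C$ is a blue clique and $D$ is a red clique of~$L_y$.
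Moreover, each vertex of either set is joined in red to half of the other.
For $u\in D$, the graph $L_u[C]$ therefore has degree $1/4$.
It is triangle-free, as its edges are red and all triples in $C$ are blue.
So it is complete bipartite with equal sides, which gives~(c).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lma:structure}]
By Lemmas~\ref{lma:algebraic} and~\ref{lma:random}, it remains to check that each of the two colour classes in the statement lies in one component.

In (a) and (b), suppose that all generic $4$-sets with a given pattern of indices are tetrahedra. Then they lie in one component.
In~(a), use the patterns $iiii$, $iiij$, $iijj$ for blue and $00ij$ for red, where $i,j$ are distinct and non-zero.
In~(b), use $2222$, $1222$, $1223$ for blue and $0033$, $0023$, $0012$, $0011$, $0111$, $1113$, $1133$, $1333$ for red.
Each list is connected through common faces and contains every edge pattern of its colour, except possibly $000$.
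An edge inside $A_0$ extends to a tetrahedron by a vertex outside~$A_0$.

In~(c), the assertion is clear for blue.
Every red edge lies in a tetrahedron with an edge $xuu'$, where $x\in C$ and $u,u'\in D$.
We can change $x$ within a component by using an edge $uu'u''$ inside~$D$.
We can change $u'$ to any $u''$ by using a vertex separated from $x$ by each of $u,u',u''$, which exists by~\eqref{eqn:halves}.
\end{proof}

\section{Proof of Lemma~\ref{lma:exact}}\label{sec:exact}

Suppose that the colouring extends to $H-X$.
Let $V'$ be the set of vertices which are not hubs.
By~\eqref{eqn:k}, $|V'|\ge4k+4$.
For an arbitrary $v\in V'$,
\begin{equation}\label{eqn:nonhub}
\parbox{0.82\textwidth}{no generic edge $yz$ of $L_v$ lies in triangles $wyz$ and $w'yz$ of $L_v$ such that $wyz$ is a red edge and $w'yz$ is a blue edge of $H$.}
\end{equation}
In each case of Lemma~\ref{lma:structure}, we first use~\eqref{eqn:nonhub} to give every vertex of $V'$ a type, and then count.

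In this section $\nN(y)$ stands for $\nN(vy)$.
In cases (a) and~(b), we call $y\notin A_0$ \emph{remote} if $\nN(y)=A_0$.
The colour of a non-generic edge of $H-X$ is found by extending it to a tetrahedron.
Note that an $o(\cdot)$ bound which holds for every member of an internal set holds uniformly, since the maximum is attained.

\subsection{Case (a)}

Put $A_*=V\setminus A_0$.
A pair in $A_*$ is \emph{inner} if it lies in one part, and \emph{crossing} otherwise.
Say that $v$ has \emph{type~$0$} if $L_v$ has no generic inner edge.
For $i\ne0$, say that $v$ has \emph{type~$i$} if $L_v$ has no generic edge between $A_0$ and~$A_i$.
By~\eqref{eqn:quarter}, type $0$ means that $\nN(y)=A_j$ for all $y\in A_j$ and $j\ne0$.
Type $i$ means that $\nN(y)=A_0$ for $y\in A_i$ and $\nN(u)=A_i$ for $u\in A_0$.

\begin{clm}
Every $v\in V'$ has a type.
\end{clm}

\begin{proof}[Proof of claim]
Suppose that a crossing edge $xy$ of~$L_v$, with $x\in A_i$ and $y\in A_j$, has a common neighbour in~$A_0$.
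By~\eqref{eqn:nonhub},
\begin{equation}\label{eqn:tighta}
\text{$\nN(x)$ and $\nN(y)$ partition $A_i\cup A_j$.}
\end{equation}
Let $x\in A_i$ have a neighbour $u\in A_0$.
If $x$ and $u$ have a common neighbour in $A_*\setminus A_i$, then~\eqref{eqn:tighta} applies.
Otherwise $\nN(x)\subseteq A_*\setminus A_i$.
In both cases $x$ is complete to~$A_0$.
So~\eqref{eqn:tighta} holds for every crossing edge avoiding the set $F$ of remote vertices. Note that $\mu(F)\le1/4$.

Suppose that $F\cap A_i$ is non-null.
Since $F$ is complete to~$A_*$, no crossing edge avoiding $F$ meets~$A_i$.
A vertex of $A_i\setminus F$ would thus be non-adjacent to $A_*\setminus(A_i\cup F)$, which has measure greater than $1/4$.
So $F=A_i$, and $v$ has type~$i$.

Suppose that $F$ is null.
Each $x\in A_i$ has a neighbour in another part $A_j$ of~$A_*$.
By~\eqref{eqn:tighta}, $x$ is complete to the third part, and hence also to~$A_j$.
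So $\nN(x)=A_i$, and $v$ has type~$0$.
\end{proof}

Assign each vertex of $V'$ to a type for which the number of forbidden edges in its link is least.
This gives an internal partition $A_0',\dots,A_3'$ of~$V'$, where $A_i'$ consists of vertices of type $i$ and differs from $A_i$ by a null set.
From now on, inner pairs refer to this partition.
An edge $uzz'$ is \emph{bad} if $u\in A_0'$ and $zz'$ is inner.
By the definition of the types, $o(n^2)$ bad edges meet~$X$.
Call $z\in V'\setminus A_0'$ \emph{heavy} if it forms a non-edge with at least a quarter of all inner pairs.

\begin{clm}\label{clm:bad}
Let $uzz'$ be an arbitrary bad edge avoiding~$X$, with $z,z'\in A_i'$.
Then $\nN(zz')=A_i$, and $z$ or $z'$ is heavy.
\end{clm}

\begin{proof}[Proof of claim]
Let $u'\in A_0$, $t,t'\in A_i$ and $y\in A_*\setminus A_i$ denote generic vertices.
The tetrahedron $uu'ty$ shows that $uty$ and $uu'y$ are red.
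The tetrahedron $ztt'y$ shows that $zty$ is blue.
So $N(uz)$ does not contain both a vertex $t$ and a vertex~$y$.
It contains some $y$ by~\eqref{eqn:quarter}, so $\nN(uz)=A_i$.
Likewise $\nN(uz')=A_i$.

The tetrahedron $uu'zy$ now shows that $uzy$ is red.
For $y\in N(zz')$, the tetrahedron $uzz'y$ shows that $zz'y$ is red.
As $zty$ and $z'ty$ are blue, no $t$ lies in $N(zz')$.
Hence $\nN(zz')=A_i$.

Let $yy'$ be a generic inner pair outside~$A_i$.
If $zyy'$ is an edge, then it is blue, by the tetrahedron $zyy't$.
Since $zz'y$ and $zz'y'$ are red, one of $zyy'$ and $z'yy'$ is a non-edge.
This applies to a proportion $2/3-o(1)$ of all inner pairs, so $z$ or $z'$ is heavy.
\end{proof}

Let $f$ be the number of heavy vertices.
If $z\in A_i'$ and $z'\in A_i$ is generic over~$z$, then $\nN(zz')=A_0$.
So by Claim~\ref{clm:bad}, each heavy vertex lies in $o(n^2)$ bad edges avoiding~$X$.
Hence there are $o((f+1)n^2)$ bad edges in all.
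Average~\eqref{eqn:k} over the pairs between $A_0'$ and $A_i'$, and over the inner pairs.
This gives
\[
|A_i'|-1\le k+o(f+1)\quad(i=1,2,3),\qquad|A_0'|+f/4\le k+o(f+1).
\]
Adding these inequalities yields $|V'|\le4k+3+o(1)$, a contradiction.

\subsection{Case (b)}

Put $M=A_1\cup A_3$, and read indices modulo~$4$.
Say that $v$ has
\begin{itemize}
\item \emph{type $0$} if $L_v$ has no generic edge inside $A_2$ or between $A_1$ and $A_3$;
\item \emph{type $2$} if $L_v$ has no generic edge between $A_0$ and $A_2$;
\item \emph{type $i$}, for odd~$i$, if $L_v$ has no generic edge between $A_0$ and $A_{-i}$ or between $A_2$ and~$A_i$.
\end{itemize}

\begin{clm}
Every $v\in V'$ has a type.
\end{clm}

\begin{proof}[Proof of claim]
Suppose that an edge $wy$ of~$L_v$, with $w\in A_2$, $y\in A_i$ and $i$ odd, has a common neighbour in~$A_0$.
By~\eqref{eqn:nonhub},
\begin{equation}\label{eqn:tightb}
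\text{$\nN(w)$ and $\nN(y)$ partition $A_2\cup A_{-i}$.}
\end{equation}
Since $w$ is adjacent to~$y$, we have $\nN(y)\ne A_2$, and so $\nN(w)\ne A_{-i}$.

Suppose that some $y\in M$ is remote, say $y\in A_3$.
Every $y'\in A_1$ is adjacent to $y$ and has a common neighbour with it in~$M$.
By~\eqref{eqn:nonhub}, $\nN(y')=A_2$.
Hence $\nN(w)=A_1$ for all $w\in A_2$.
So~\eqref{eqn:tightb} fails for every edge between $A_2$ and~$A_3$.
Thus all of $A_3$ is remote, and $v$ has type~$1$.

Suppose now that no vertex of $M$ is remote and that $v$ does not have type~$2$.
Let $w\in A_2$ have a neighbour $u\in A_0$.
Either $u$ and $w$ have a common neighbour in~$M$, and~\eqref{eqn:tightb} applies, or $\nN(w)\subseteq M$.
So $w$ is complete to~$A_0$, and~\eqref{eqn:tightb} holds for every neighbour $y\in M$ of~$w$.
If $w$ has a neighbour in~$A_i$, then $\nN(w)\ne A_{-i}$, so it also has one in~$A_{-i}$.
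Therefore $\nN(w)=A_2$, and $\nN(y)=A_{-i}$ for all $y\in A_i$ with $i$ odd.
No other vertex of $A_2$ is remote, since it is not adjacent to~$w$.
So the same argument applies to it, and $v$ has type~$0$.
\end{proof}

Choose $x,w\in A_2$, $u\in A_0$, $y_1\in A_1$ and $y_3\in A_3$, generic over~$X$.
At most $4k$ vertices form a non-edge with one of the pairs $xu$, $xw$, $xy_1$ and $xy_3$, and these vertices include $u$ and~$w$.
Since $|V'|\ge4k+4$, some $v\in V'\setminus\{x,y_1,y_3\}$ forms an edge with all four pairs.
The types show that $v\notin X$.
All generic edges on $xu$ are red and all those on $xw$ are blue.
So $xvu$ is red and $xvw$ is blue, and the edges $xvt$ with $t$ generic take both colours.

Suppose that $v$ has type $0$ or~$2$.
Then $L_x$ and $L_v$ both contain all generic pairs between $A_0\cup A_2$ and~$M$.
The set $N(xv)$ meets both of these halves in positive measure.
So all edges $xvt$ with $t$ generic have the same colour, a contradiction.

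Suppose that $v$ has odd type.
For generic $t\in A_1$ and $t'\in A_3$, the triple $vtt'$ is an edge.
It is red, because it extends to a tetrahedron by a vertex of~$M$.
As $xtt'$ is blue, $N(xv)$ does not meet both $A_1$ and~$A_3$.
So $\nN(xv)=A_i=\nN(xy_i)$ for some odd~$i$.
Hence $K(xvy_i)=N(vy_i)\setminus A_i$ has measure at least $1/2$.
The red neighbourhood of the pair $xy_i$ is~$A_0$ and its blue neighbourhood is $A_2\cup A_{-i}$.
It follows that $xvy_i$ is blue, $K(xvy_i)=A_2\cup A_{-i}$ and $\nN(vy_i)=A_0$.
Now take $t\in A_{-i}$ and $t'\in A_i$.
The tetrahedron $vy_itt'$ has the blue face $vy_it$ and the red face $y_itt'$, a contradiction.

\subsection{Case (c)}

Say that $v$ has \emph{type $D$} if $L_v[C]$ is generically complete bipartite, with two \emph{sides} of measure $1/4$.
Say that $v$ has \emph{type $C$} if $L_v[C]$ is generically complete and $N(vu)\cap C$ is a side of $u$ for every generic $u\in D$.

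\begin{clm}
Every $v\in V'$ has a type.
\end{clm}

\begin{proof}[Proof of claim]
For $x\in C$, put $g(x)=\mu(\nN(x)\cap D)\le1/4$.
Then $x$ has degree at least $1/4+g(x)$ in $L_v[C]$.
Let $F=\{x\in C:g(x)>0\}$.
If $F$ is null, then $L_v[C]$ is triangle-free by~\eqref{eqn:nonhub}, so $v$ has type~$D$.

Suppose that $F$ is non-null.
Every edge of $L_v[C]$ meeting $F$ lies in a triangle of $L_v[C]$.
By~\eqref{eqn:nonhub}, its ends have no common neighbour $u\in D$ which separates them.
If some $u\in D$ had neighbours $x,y\in F$ on different sides, then $u$ would miss the neighbours of $x$ on the side of~$y$ and the neighbours of $y$ on the side of~$x$.
By~\eqref{eqn:halves}, these sets have total measure greater than $1/4$, which is impossible.
So $u$ is adjacent to at most half of~$F$, again by~\eqref{eqn:halves}.

Averaging shows that $g=1/4$ on $F$ and that each $u$ has a neighbour $x\in F$.
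This $x$ is complete to~$C$, so $N(vu)\cap C$ is the side of $u$ containing~$x$.
Averaging once more gives $g=1/4$ on all of~$C$. So $v$ has type~$C$.
\end{proof}

The types are distinguished by the density of $L_v[C]$, so they give an internal partition $C',D'$ of~$V'$.
Put $c=|C'|$ and $d=|D'|$. Both are $(1/2+o(1))n$.
For each $u\in D'$, represent its sides internally by a maximum cut of $L_u[C]$.
Then split $C'$ into two \emph{$u$-groups}, placing $y$ according to which side of $u$ contains more of $N(uy)$.

Let $u\in D'\setminus X$ and $y\in C'\setminus X$ be arbitrary, and let $s,t\in C$ be generic.
The edge $yst$ is blue.
If $ust$ is an edge, then it is red, as $K(ust)\subseteq D$.
So $N(uy)\cap C$ cannot meet both sides of~$u$, and it therefore equals one side.
For $t$ on this side we have $K(uyt)\subseteq D$.
Thus $uyt$ lies in a tetrahedron with a face $uu't$, where $u'\in D$ is generic.
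All generic edges on $u't$ are red, so $uyt$ is red.

Call a triple $uyy'$ \emph{aligned} if $u\in D'$ and $y,y'$ lie in the same $u$-group.
Call it \emph{bad} if it is also an edge.
By the definition of the types, $o(n^2)$ bad triples meet~$X$.
Call a pair $yy'$ in $C'$ \emph{exceptional} if it lies in a bad triple $uyy'$ avoiding~$X$.
In that case, every edge $yy't$ with $t\in C$ generic is blue, since it extends to a tetrahedron by another vertex of $N(yy')\cap C$.
So $yy'$ has no generic neighbour on the side $N(uy)\cap C=N(uy')\cap C$.
Hence $\nN(yy')$ is this side of~$u$.
In particular, $u'yy'$ is an edge for every generic $u'\in D$.
It is not aligned, since otherwise $\nN(yy')$ would be a side of~$u'$, contrary to~\eqref{eqn:halves}.
So each exceptional pair lies in $o(n)$ aligned triples.

Let $E$ be the number of exceptional pairs and $\Sigma$ the number of aligned triples.
By convexity, $\Sigma\ge dc(c-2)/4$.
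Counting aligned non-edges by~\eqref{eqn:k}, first through pairs inside $C'$ and then through pairs between $C'$ and~$D'$, we obtain
\[
\Sigma\le k\Big(\binom c2-E\Big)+o(nE+n^2)\qquad\text{and}\qquad2\Sigma\le kcd+o(nE+n^2).
\]
Divide the first inequality by $\binom c2$ and the second by $cd$, and add them.
Since $kE/\binom c2=(2+o(1))E/n$, this gives
\[
\frac d2-\frac d{2(c-1)}+\frac c2-1\le2k+o(1).
\]
Hence $|V'|=c+d\le4k+3+o(1)$.
This contradiction completes the proof of Lemma~\ref{lma:exact}.\qed

\section{Closing remarks}

The bound $4k+3$ is attained in cases (a) and~(c).
For~(a), this is the construction of Proposition~\ref{prp:lower}.
For~(c), take a normalised Hadamard matrix of order $2k+2$.
Let $C$ be its set of rows and $D$ its set of non-constant columns, and let the non-edges consist of two rows and a column in which they agree.
Then $n=4k+3$, every pair lies in at most $k$ non-edges, and no tetrahedron has exactly three vertices in~$C$.

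The computer-assisted bound (T3) is used only when $H$ has a single component.
Since we argue through an ultraproduct, we obtain no explicit value of~$n_0$.

\begin{qns}
What is the smallest $n_0$ for which Theorem~\ref{thm:main} holds?
\end{qns}

For large $n\in4\mathbb Z$, Theorem~\ref{thm:main} and~\cite{KM} show that the threshold for a squared Hamilton cycle exceeds the threshold for a $K_4^3$-factor by one or two.
It would be interesting to know whether the corresponding difference is bounded for $K_5^3$.

\end{document}
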